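# Random Multiplexing: Universal State Evolution and Exact Performance Limits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Random multiplexing precodes the input of a linear Gaussian channel with random phases, a fast unitary transform and a random interleaver. Its optimality has rested on two unproved statements. The first, conjectured by Liu, Chi, Huang and Zhang, is that the state evolution (SE) of AMP-type detectors is accurate on every norm-bounded, spectrally convergent channel. The second is that the replica formulas give the true performance limits. This paper proves both. We identify the largest class $\mathscr Q$ of randomly phased matrices on which SE holds, and give a necessary and sufficient condition for a transform to carry every such channel into $\mathscr Q$. On all of $\mathscr Q$, the constrained capacity converges to the minimum of the replica potential, for every signal-to-noise ratio (SNR) and every input law of finite variance. No uniqueness of the fixed point is assumed. For finite constellations, the minimum mean-square error (MMSE) and the maximum *a posteriori* (MAP) bit-error rate (BER) converge to their replica values at all but countably many SNRs. Hence Fourier, Hadamard and Haar multiplexing have the same limits, and under the usual unique-fixed-point assumption OAMP/VAMP attains the true MAP BER.

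## I. Introduction

A waveform that diagonalizes or sparsifies a wireless channel is tied to a particular channel model. Random multiplexing, developed by Liu et al. [1], avoids this dependence. It multiplies the symbols by $\Xi=\Pi UD$, where $D$ is a diagonal matrix of random phases, $U$ is a fast unitary transform and $\Pi$ is a random permutation. The aim is to make the equivalent channel $A\Xi$ behave like a unitarily invariant matrix, so that orthogonal or vector approximate message passing (OAMP/VAMP) [2], [3] and memory AMP (MAMP) [4] can be used. A proof that this design is optimal must determine both the performance of these detectors and the best performance of any detector.

### A. State Evolution

SE is rigorous for unitarily invariant matrices [3], [5]. Dudeja, Sen and Lu [6] extended it, over the reals, to a class $\mathscr U$ defined by entrywise bounds of order $N^{-1/2+\epsilon}$.

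Theorem 1 of [1] places $A\Xi$ in the complex analogue of $\mathscr U$ under two conditions. The entries of $U$ must be $O(N^{-1/2+\epsilon})$, and the off-diagonal entries of each $(A^{\rm H}A)^k$ must sum to $O(N^{1/2+\epsilon})$. Without the second condition, $A\Xi$ can lie outside $\mathscr U$. Conjecture 1 of [1] asserts that SE nevertheless holds, on a larger class that covers all channels. The validity of SE on the complex version of $\mathscr U$ is itself assumed in [1] and in the later work [9].

### B. Replica Predictions

The optimality in [1] is measured against the replica formulas of [10], [11]. These are proved for IID Gaussian matrices [12], [13], for certain products with a Gaussian factor [14], and for orthogonally invariant matrices whose spectrum lies in a short interval [15]. Recent work on random precoding still assumes them [17]. Whether Bayes-optimal performance is universal over structured matrices is posed as an open problem in [15] and [16, Sec. 4.5.3].

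### C. Contributions

1. We show that $A\Xi\in\mathscr Q$ for every norm-bounded, spectrally convergent $A$ if and only if $\sum_{i,j}|U_{ij}|^4=o(N)$ (Theorem 1).
2. We prove complex SE on $\mathscr Q$ and show that this class cannot be enlarged (Theorem 2). This settles Conjecture 1 of [1].
3. We prove the replica formula for the constrained capacity on $\mathscr Q$, including the regime of several fixed points (Theorem 3). To our knowledge, this generality is new even for Haar matrices.
4. We determine the true MMSE and MAP BER, and characterize when OAMP/VAMP attains the MMSE (Theorem 4 and Corollary 2).

### D. Related Works

*1) Comparison with Algorithmic Universality:* The results of [6]–[8] describe a bounded number of iterations of a first-order method. Our proof of Theorem 2 follows the graph-expansion strategy of [7], [8] and the conditioning method of [3], [5], under a weaker delocalization hypothesis. Theorems 3 and 4 concern the posterior itself and need a different method.

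*2) Comparison with Invariant Spin Glasses:* The free energies obtained in [18], [19] concern unplanted Ising models with Haar eigenvectors. Here the matrix may be deterministic apart from $N$ phases.

*3) Connection to Earlier Techniques:* The resolvent form of the posterior covariance is the expectation-consistent ansatz of Opper and Winther [20]. We prove a version of it. The proof uses generic side information, as in [31], and the decomposition of polynomials into nearly Gaussian pieces due to De and Servedio [22]; see also [23]. Using convexity to select among fixed points is in the spirit of [21].

### E. Notations

For an $N\times N$ matrix $X$, $\|X\|$ is the operator norm, and
$$\tau(X)=\tfrac1N\operatorname{tr}X,\qquad \|X\|_\tau^2=\tau(X^{\rm H}X),\qquad |X|_4^4=\tfrac1N\sum_{i,j}|X_{ij}|^4 .$$
We often use
$$|X|_4^4\le \max_{i,j}|X_{ij}|^2\,\|X\|_\tau^2\le\|X\|^2\|X\|_\tau^2. \tag{1}$$
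Scalars stand for multiples of the identity. Matrix inequalities are in the semidefinite order, and $X\wedge t$, $X\vee t$ are spectral truncations. Logarithms are natural.

### F. Paper Outline

Section II gives the model. Section III treats the class $\mathscr Q$ and SE. Section IV gives the exact limits, and Section V discusses their scope. The main proofs are in the appendices.

## II. Preliminaries

### A. Linear Systems with Random Multiplexing

We consider
$$y=JDs+n,\qquad n\sim\mathcal{CN}(0,\sigma^2I),\qquad B=\sigma^{-2}J^{\rm H}J,$$
where $D=\operatorname{diag}(e^{i\theta_j})$ has IID uniform phases. Random multiplexing is the case $J=A\Pi U$, with $U$ unitary and $\Pi$ a uniform permutation matrix.

**Assumption 1.** The norms $\|B\|$ are bounded, and the spectral law of $B$ converges to a law $\mu\ne\delta_0$ with moments $\mu_k$. The entries of $s$ are IID with mean $0$ and variance $1$. The variables $J,D,s,n$ are independent.

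The receiver knows $J$ and $D$. All information quantities and posteriors are conditioned on them.

### B. Replica Potential

For a scalar symbol $s$ and $z\sim\mathcal{CN}(0,1)$, put
$$C(\rho)=I(s;\sqrt\rho\,s+z),\qquad v(\rho)=C'(\rho)={\rm mmse}(\rho),\qquad \gamma(\rho)=\frac1{v(\rho)}-\rho .$$
The *replica potential* is
$$\Phi(\rho)=C(\rho)+\int\log\big(1+(\lambda-\rho)v(\rho)\big)\,\mu(d\lambda). \tag{2}$$
A *fixed point* is a solution of
$$v(\rho)=\int\frac{\mu(d\lambda)}{\gamma(\rho)+\lambda}. \tag{3}$$
In terms of the R-transform, (3) reads $\rho=\mathcal R_\mu(-v)$. At a fixed point, $\Phi=\int_0^v\mathcal R_\mu(-t)\,dt+C(\rho)-\rho v$. These are the replica equation and the replica capacity used in [1].

**Lemma 1 (Minimizers).** The function $\Phi$ attains its minimum in $[0,\max\operatorname{supp}\mu]$. Suppose that $s$ is nonconstant and finite-valued, possibly plus an independent circular Gaussian. Then $\gamma'>0$ on $(0,\infty)$, and every minimizer is a fixed point.

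*Proof.* Let $\Sigma$ be the scalar posterior variance. By [26], $-v'\ge\mathbb E\Sigma^2\ge v^2$, so $\gamma'\ge0$. For finite-valued $s$, $\Sigma$ is positive with infimum zero, so the second inequality is strict. Adding a Gaussian transforms $\Sigma$ affinely, at a changed SNR. Both claims now follow from
$$\Phi'(\rho)=\gamma'(\rho)\int\Big(\frac1{\gamma+\lambda}-\frac1{\gamma+\rho}\Big)\mu(d\lambda).\qquad\blacksquare$$

### C. Key Challenges

The matrix $J$ has neither independent entries nor rotational invariance, so Gaussian interpolation and spherical integrals are unavailable. Moreover, when (3) has several solutions, AMP need not approximate the posterior. Universality of the algorithm then does not determine the capacity.

## III. The Universality Class $\mathscr Q$

### A. Random Transform Matrices

**Definition 1 (Class $\mathscr Q$).** We write $JD\in\mathscr Q$ if $\|B\|$ is bounded and $|B^k-\mu_k|_4\to0$ for every $k\ge1$.

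For random $J$, convergence in probability is meant. By passing to subsequences, it suffices to prove results on $\mathscr Q$ for deterministic $J$. By (1), $\mathscr U\subset\mathscr Q$.

**Theorem 1 (Arbitrary Channels).** We have $A\Pi UD\in\mathscr Q$ for every norm-bounded, spectrally convergent $A$ if and only if $|U|_4\to0$.

*Proof.* See Appendix A. ∎

**Remark.** The condition holds whenever $\max|U_{ij}|\to0$, at any rate. It covers Fourier, cosine, Hadamard and Haar transforms, and block-diagonal Fourier transforms whose block length tends to infinity. Multi-layer transforms whose last factor is $\Pi UD$ are covered by absorbing the other layers into $A$.

### B. State Evolution

Let $B_D=D^{\rm H}BD$. Let $a_j=(s_j,g_j)$ be IID, with $s_j$ bounded and $g_j\sim\mathcal{CN}(0,1)$ independent of it. Consider
$$z_t=\sum_{i\le t}p_{ti}(B_D)\,f_i(a,z_1,\dots,z_{i-1}), \tag{4}$$
where the $f_i$ are Lipschitz and act entrywise, and the $p_{ti}$ are continuous with $\int p_{ti}\,d\mu=0$. Define jointly circular Gaussians $Z_t$, independent of $a$, by
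$$\mathbb E Z_t\overline{Z_{t'}}=\sum_{i,i'}\int p_{ti}\overline{p_{t'i'}}\,d\mu\;\mathbb E F_i\overline{F_{i'}},\qquad F_i=f_i(a,Z_1,\dots,Z_{i-1}).$$
The recursion is *divergence-free* if $\mathbb E F_i\overline{Z_l}=0$ for all $l<i$.

**Theorem 2 (Maximal Class for SE).** If $JD\in\mathscr Q$ and (4) is divergence-free, the empirical law of $(a,z_1,\dots,z_t)$ converges to the law of $(a,Z_1,\dots,Z_t)$, in Wasserstein-2 distance and in probability. Conversely, under Assumption 1, if this holds for all such recursions with $t=1$, then $JD\in\mathscr Q$.

*Proof.* See Appendix B. ∎

**Corollary 1 (Conjecture 1 of [1]).** If $|U|_4\to0$, the SE of OAMP/VAMP and MAMP with bounded symbols and entrywise Lipschitz denoisers is accurate on every norm-bounded, spectrally convergent channel.

*Proof.* In the symbol domain, the input error of the denoiser has the law of
$$\big(Q_t(B_D)B_D-1\big)s+\sum_iP_{ti}(B_D)s_i^{\rm out}+Q_t(B_D)B_D^{1/2}g,$$
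where $\int\lambda Q_t\,d\mu=1$ and $\int P_{ti}\,d\mu=0$. After centering the last filter, this is a multiple of $g$ plus a vector of the form (4). By Stein's lemma, divergence-free denoisers give a divergence-free recursion. Apply Theorems 1 and 2. ∎

## IV. Exact Performance Limits

### A. Constrained Capacity

**Theorem 3 (Exact Constrained Capacity).** Under Assumption 1, if $JD\in\mathscr Q$, then
$$\lim_{N\to\infty}\frac1N I(s;y)=\min_{\rho\ge0}\Phi(\rho).$$

*Proof.* See Appendices C and D. ∎

The main step shows that the averaged posterior covariance has the form $(\Gamma+B)^{-1}$ with $\Gamma$ approximately sparse. This holds for every bounded $B$ after a generic perturbation, and it comes from invariance under a common rotation of all phases. Two variational arguments then give matching bounds.

### B. MMSE and MAP BER

**Theorem 4 (Exact Decoupling).** Under the hypotheses of Theorem 3, suppose that the constellation is finite and that $\Phi$ has a unique minimizer $\rho^*$. For a uniformly random index $j$, the posterior $\Pr(s_j=\cdot\mid y)$ converges in law to $\Pr(s=\cdot\mid\sqrt{\rho^*}s+z)$. In particular, the MMSE converges to $v(\rho^*)$, and the MAP BER converges to that of the scalar channel at SNR $\rho^*$.

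For a fixed channel sequence, the minimizer is unique for all but countably many $\sigma$.

*Proof.* See Appendix E. ∎

**Corollary 2 (MAP Optimality).** In the setting of Theorem 4, let $\rho_{\rm alg}$ be the smallest fixed point. As $N\to\infty$ and then $t\to\infty$, OAMP/VAMP attains the MMSE if and only if $\rho_{\rm alg}=\rho^*$. In that case it also attains the MAP BER. In particular, it attains both when (3) has a unique solution.

*Proof.* By Theorem 2, its effective SNR obeys
$$\rho_{t+1}=\Big(\int\frac{\mu(d\lambda)}{\gamma(\rho_t)+\lambda}\Big)^{-1}-\gamma(\rho_t),\qquad\rho_0=0.$$
This map is nondecreasing by Lemma 1 and the Cauchy–Schwarz inequality, so $\rho_t\uparrow\rho_{\rm alg}$. Since $v$ is strictly decreasing, Theorem 4 gives the claim. ∎

The same conclusion holds for the optimized MAMP of [4], whose SE has the same limit.

## V. Discussions

The proof of Theorems 3 and 4 uses the continuous phases in $D$, which are part of the multiplexer in Theorem 1 and Conjecture 1 of [1]. It does not cover $D=I$ or random signs, and it gives no rate of convergence. Theorem 2 concerns entrywise denoisers, so the assumptions on channel decoders made in [1] are not addressed.

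## VI. Conclusion

Any transform with $|U|_4\to0$, combined with random phases and an interleaver, has the same SE and the same information-theoretic limits as Haar multiplexing. These limits are given by the replica potential, on every norm-bounded, spectrally convergent channel.

## Appendix A: Proof of Theorem 1

*Sufficiency.* Let $R=(A^{\rm H}A)^k-\tau((A^{\rm H}A)^k)$. We show that $\mathbb E|U^{\rm H}\Pi^{\rm H}R\Pi U|_4\to0$.

Fix $L\ge2$ and group all but fewer than $L$ coordinates into blocks $\alpha$ of size $L$. In law $\Pi=\Pi_0\Pi_1$, where $\Pi_0$ is uniform and $\Pi_1$ permutes each block independently. Let $Q=\bigoplus Q_\alpha$ project onto the vectors that sum to zero on each block and vanish elsewhere. Put $R'=Q\Pi_0^{\rm H}R\Pi_0Q$. A rank count gives
$$\|R'-\Pi_0^{\rm H}R\Pi_0\|_\tau^2=O(1/L+L/N).$$

The average of $\Pi_1^{\rm H}R'\Pi_1$ over $\Pi_1$ is $\bigoplus r_\alpha Q_\alpha$, where $r_\alpha=\operatorname{tr}R'_{\alpha\alpha}/(L-1)$. Up to $O(1/L)$, $r_\alpha$ is the mean of $L$ diagonal entries of $R$ sampled without replacement. Hence $\mathbb Er_\alpha^2=O(1/L)$. By (1), both this average and the error in $R'$ are negligible as $N\to\infty$ and then $L\to\infty$.

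It remains to bound $W=U^{\rm H}(\Pi_1^{\rm H}R'\Pi_1-\bigoplus r_\alpha Q_\alpha)U$, given $\Pi_0$. Put
$$P_{\alpha j}=\sum_{i\in\alpha}|U_{ij}|^2,\qquad S_{\alpha\beta}=\|R'_{\alpha\beta}\|^2.$$
The entry $W_{jk}$ is a sum of terms indexed by $(\alpha,\beta)$. Each term is centered in each block permutation on which it depends, and its squared modulus is at most $4P_{\alpha j}S_{\alpha\beta}P_{\beta k}$. Two applications of Burkholder's inequality give $\mathbb E|W_{jk}|^4=O([P^{\rm T}SP]_{jk}^2)$. The row and column sums of $P$ and $S$ are $O_L(1)$, so their operator norms are too. Therefore
$$\mathbb E|W|_4^4=O_L(\|P\|_F^2/N)=O_L(|U|_4^4)\to0.$$

*Necessity.* Take $A^{\rm H}A=1+R$, where $R$ is diagonal with IID uniform signs. Almost every such sequence is admissible, so $\mathbb E|U^{\rm H}RU|_4^4\to0$. With $P_{ij}=|U_{ij}|^2$, we have $\mathbb E|[U^{\rm H}RU]_{jk}|^2=[P^{\rm T}P]_{jk}$. Hence
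$$\mathbb E|U^{\rm H}RU|_4^4\ge\|P^{\rm T}P\|_\tau^2\ge\tau(P^{\rm T}P)^2=|U|_4^8.\qquad\blacksquare$$

## Appendix B: Proof of Theorem 2

### A. Graph Sums

Call a bounded matrix sequence *admissible* if it equals a fixed polynomial in $B$ up to $o(1)$ in $\|\cdot\|_\tau$. Call a directed multigraph *balanced* if in-degree equals out-degree at every vertex.

**Lemma 2 (Balanced Graphs).** Let $JD\in\mathscr Q$. Let $H$ be connected and balanced, with an admissible matrix $M_e$ on each edge. Then
$$\frac1N\sum_{i:V(H)\to[N]}\ \prod_{e=(a,b)}M_e(i_a,i_b)$$
has a limit depending only on $H$, the polynomials and $\mu$.

*Proof.* We induct on the number of vertices. The diagonal part of an admissible matrix is a scalar up to $o(1)$ in $\|\cdot\|_\tau$, which settles the case of one vertex. Split each non-loop edge into a scalar and a centered part. A scalar contracts the edge, so we may assume that $|M_e|_4\to0$ on non-loop edges.

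All cuts of $H$ have even size. Let $S$ be a minimal vertex set with exactly two boundary edges, or let $S=V(H)$ if there is none.

Suppose that $|S|\ge2$. Then $H[S]$, with its two attachment points joined by an extra edge if they exist, is 4-edge-connected. Remove the extra edge and one non-loop edge $e_0$. Every partition into $k$ parts still has at least $2k-2$ crossing edges. By the Nash-Williams–Tutte theorem [28], two edge-disjoint spanning trees remain.

Apply Cauchy–Schwarz to the two trees and sum from the leaves, using the bounded row and column norms. With any one index fixed, the absolute sum over $H[S]$ is $O(1)$. Fixing an endpoint of $e_0$ shows that the full absolute sum is
$$O\Big(\sum_i\max_j|M_{e_0}(i,j)|\Big)=o(N).$$

If $S=V(H)$, the limit is therefore zero. Otherwise, summing over $S$ with the attachment indices fixed defines a matrix $W$. If $|S|\ge2$, the two bounds and the Schur test give $\|W\|=O(1)$ and $\|W\|_\tau\to0$. If $|S|=1$, then $W$ is a product of diagonal parts. In both cases $W$ is admissible. Replace $S$ and its boundary edges $e,e'$ by one edge carrying $M_eWM_{e'}$, and use the induction hypothesis. ∎

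### B. Polynomial Recursions

Let all $p_{ti}$ and $f_i$ be polynomials, with conjugate variables allowed. An empirical moment of the iterates is a linear combination of sums over directed trees. An edge from $j$ to $k$ carries the phase $e^{i(\theta_k-\theta_j)}$.

Group the terms by which indices coincide. Averaging over $D$ leaves only balanced quotient graphs. Möbius inversion removes the constraint that the remaining indices be distinct, and it preserves balance. By Lemma 2, the expectation has a limit that depends on $B$ only through $\mu$. In the variance, only pairs of trees sharing an index contribute. Their quotients are connected, so the variance is $O(1/N)$.

We may therefore compute the limit for $B_D=O^{\rm H}\Lambda O$ with $O$ Haar, a model that lies in $\mathscr Q$ by Theorem 1. Process the products $z=O^{\rm H}p(\Lambda)Of$ one at a time. The induction hypothesis is that, in empirical moments, the vectors $z$ are jointly Gaussian and independent of $a$, and the vectors $Of$ are jointly Gaussian and independent of $\Lambda$.

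Given the past, $O$ is known on the span of the earlier $f$'s and $z$'s, and is Haar on the complement. The divergence-free condition makes every $f$ asymptotically orthogonal to every $z$. Thus the new $Of$ is a combination of the earlier $Of$'s and a fresh Gaussian vector, up to an error vanishing in every empirical moment. Since $\int p\,d\mu=0$, the vector $p(\Lambda)Of$ is asymptotically orthogonal to all the $Of$'s. Thus the new $z$ is likewise a combination of the earlier $z$'s and a fresh Gaussian vector.

A vector that is asymptotically in the span of earlier ones is replaced by the corresponding combination. This is harmless because all empirical moments are bounded. Taking inner products gives the stated covariances.

### C. Approximation and Converse

We approximate inductively by polynomial recursions. Each $p_{ti}$ is a uniform limit of centered polynomials.

Suppose that the earlier iterates are approximated in mean square by polynomial iterates $\tilde z$, whose Gaussian limit $\tilde Z$ is close to $Z$ under a jointly circular Gaussian coupling. Approximate $f_i$ in $L^2(a,\tilde Z)$ by a polynomial, and subtract its projection on the span of $\tilde Z$. This projection is small, because $F_i$ is orthogonal to every variable of the coupled Gaussian family. The resulting $\tilde f_i$ is divergence-free, and
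$$\|f_i(a,z)-\tilde f_i(a,\tilde z)\|\le{\rm Lip}(f_i)\|z-\tilde z\|+\|(f_i-\tilde f_i)(a,\tilde z)\|.$$
After division by $\sqrt N$, the last term converges to its small $L^2$ value. This closes the induction.

For the converse, take $p(\lambda)=\lambda^k-\mu_k$ and compare $f_1=1$ with $f_1=g$. The two Gaussian limits coincide, and eighth moments are bounded. The expected empirical fourth moments differ by exactly $|p(B)|_4^4$, which must therefore tend to zero. ∎

## Appendix C: Proof of Theorem 3

### A. Reduction and Limit Objects

For use in Appendix E, we also allow the receiver to know labels $\ell_j$, with $(s_j,\ell_j)$ IID and finite-valued. Then $C$ and $v$ are conditional on $\ell$. Lemma 1 is unchanged provided $s$ is not a function of $\ell$.

We use two known facts about $I(x;B^{1/2}x+z)$, with $z$ standard Gaussian.

* It is concave in $B\ge0$. Its gradient is the error covariance $V$ of the posterior mean, which is decreasing in $B$ [26].
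* If $\|B\|=O(1)$ and the inputs have power $O(N)$, it is $O(\sqrt N)$-Lipschitz in the input law for the Wasserstein-2 distance [27].

By the second fact and the concavity of $C$, both sides of Theorem 3 are continuous in the symbol law. It therefore suffices to treat
$$x_j=e^{i\theta_j}s_j+g_j,\qquad g_j\sim\mathcal{CN}(0,\varepsilon),$$
with $\varepsilon>0$ and $s_j$ finite-valued. From now on $C,v,\gamma,\Phi$ refer to this input. Revealing $s$ and using the best linear estimator give, respectively,
$$(\varepsilon^{-1}+B)^{-1}\le V\le(\gamma(0)+B)^{-1}. \tag{5}$$

It suffices to prove the limit along an arbitrary free ultrafilter. In Appendices C and D, all limits in $N$ are along it. Let $\mathcal M$ be the algebra of bounded matrix sequences modulo those with $\|X\|_\tau\to0$. It is a von Neumann algebra with trace $\tau$ [29]. Its order intervals are weakly compact in $L^2(\tau)$.

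Let $\mathcal L\subset\mathcal M$ be the von Neumann algebra generated by the sequences with boundedly many nonzero entries in each row and column. We call its elements *local*. Write $\hat X$ for the trace-preserving conditional expectation of $X$ onto $\mathcal L$, and $X^\circ=X-\hat X$. Then
$$\hat X=0\iff\tfrac1N\textstyle\sum_j\max_i|X_{ij}|\to0\iff|X|_4\to0. \tag{6}$$
Indeed, the last two conditions are equivalent for bounded $X$, and they make $X$ orthogonal to sparse matrices. Conversely, test $X$ against the sparse matrix of its entries of modulus above a fixed threshold. In particular, on $\mathscr Q$,
$$\widehat{f(B)}=\textstyle\int f\,d\mu\quad\text{for every continuous }f. \tag{7}$$

For $0\le R\in\mathcal M$, let $\mathcal I(R)=\lim N^{-1}I(x;R^{1/2}x+z\mid\theta,\ell)$. This function is concave, increasing and Lipschitz for $\|\cdot\|_\tau$. Moreover,
$$\mathcal I(R)\ge\tau(C(R)). \tag{8}$$
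To see this, consider $R\vee t$ at finite $N$. Its normalized information has derivative $\tau(1_{R<t}V)\le\tau(1_{R<t})v(t)$, and the right side is the derivative of $\tau(C(R\vee t))$. The two functions agree for large $t$.

**Proposition 1 (Local Resolvent Form).** For every $R\ge0$ in $\mathcal M$, the function $\mathcal I$ has a supergradient $V(R)$ at $R$ that satisfies (5) and
$$V(R)^{-1}-R\in\mathcal L.$$
Moreover, $V(R+h)$ decreases in the scalar $h$, and $\mathcal I$ is Gâteaux differentiable at $R+h$ for all but countably many $h>0$.

*Proof.* See Appendix D. ∎

### B. Mixtures of Resolvents

Fix $R\ge0$. For positive invertible $\Gamma_a,\Gamma_b\in\mathcal L$, put $V_a=(\Gamma_a+R)^{-1}$, $V_b=(\Gamma_b+R)^{-1}$ and $\delta=\Gamma_b-\Gamma_a$. Since $V_a\delta V_b=V_a-V_b$,
$$q(a,b):=\tau(V_a^\circ\delta V_b^\circ\delta)=\tau\big(\delta(\hat V_a-\hat V_b)\big)-\tau(\hat V_a\delta\hat V_b\delta). \tag{9}$$
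This quantity is symmetric in $a,b$.

**Lemma 3 (Pairs).** We have $q(a,b)\ge0$ in each of the following cases.

1. $\delta\ge0$.
2. $\hat V_a=\nu(\Gamma_a)$ and $\hat V_b=\nu(\Gamma_b)$, where $\nu(t)=1/(t+\varrho(t))$ with $\varrho\ge0$ nondecreasing.

*Proof.* In case 1, let $X=\delta^{1/2}V_a\delta^{1/2}$ and $f(t)=t/(1+t)$, so that $\delta^{1/2}V_b\delta^{1/2}=f(X)$. Let $P$ be the spectral measure of $X$. The measure $\tau(\hat P(dt)\hat P(dt'))$ is positive and symmetric, with marginals $\tau(P(dt))$. Hence
$$q=\tau(Xf(X))-\tau\big(\hat X\widehat{f(X)}\big)=\tfrac12\iint(t-t')(f(t)-f(t'))\,\tau\big(\hat P(dt)\hat P(dt')\big)\ge0.$$
In case 2, let $P_a,P_b$ be the spectral measures of $\Gamma_a,\Gamma_b$. Then (9) gives
$$q=\iint(t'-t)(\varrho(t')-\varrho(t))\,\nu(t)\nu(t')\,\tau\big(P_a(dt)P_b(dt')\big)\ge0.\qquad\blacksquare$$

**Lemma 4 (Mixtures).** Let $a,b$ be IID random indices, $\bar V=\mathbb EV_a$, and $V$ positive and invertible. Suppose that
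$$\tau\big((V-\bar V)\Delta\big)\ge0\quad\text{for }\Delta=-R\text{ and for all }0\le\Delta\le1. \tag{10}$$
Then
$$\tau\big(V^\circ(V^{-1}-R)\big)\le-\tfrac12\mathbb E\,q(a,b).$$
If $R$, $V^{\pm1}$ and $\Gamma_a^{\pm1}$ stay bounded and (10) holds up to $o(1)$, the conclusion holds up to $o(1)$.

*Proof.* With $Z=\widehat{RV}$, define
$$Q(V)=\operatorname{Re}\tau(Z^2)-\tau(Z)+\tau\big(\hat V(R-RVR)\big).$$
From $\Gamma_aV_a=1-RV_a$ and $\Gamma_aV_a\Gamma_a=\Gamma_a-R+RV_aR$ we get
$$\mathbb E[\Gamma_aV_a^\circ]=-(R\bar V)^\circ,\qquad \mathbb E[\Gamma_aV_a^\circ\Gamma_a]=(R\bar VR-R)^\circ.$$
Expanding the definition of $q$ now gives
$$\tfrac12\mathbb Eq=\tau\big(\bar V^\circ(R\bar VR-R)\big)-\operatorname{Re}\tau\big(((R\bar V)^\circ)^2\big)=Q(\bar V).$$

By (10), $\Lambda=V-\bar V$ satisfies $\Lambda\ge0$ and $R\Lambda=0$. Since $R-R\bar VR\ge0$, it follows that $Q(V)\ge Q(\bar V)$. In the approximate case, the negative part of $\Lambda$ and the product $R\Lambda$ are $o(1)$ in $\|\cdot\|_\tau$, so this holds up to $o(1)$.

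Finally, put $\Gamma=V^{-1}-R$ and $Y=\widehat{\Gamma V}=1-Z$. Substitution gives
$$Q(V)=-\tau(V^\circ\Gamma)+\operatorname{Re}\tau(Y^2)-\tau(\hat V\Gamma V\Gamma).$$
The local part of $(\Gamma-Y\hat V^{-1})V(\Gamma-Y\hat V^{-1})^{\rm H}$ is positive, so $\widehat{\Gamma V\Gamma}\ge Y\hat V^{-1}Y^{\rm H}$. Hence
$$\tau(\hat V\Gamma V\Gamma)\ge\|\hat V^{1/2}Y\hat V^{-1/2}\|_\tau^2\ge|\tau(Y^2)|,$$
and $Q(V)\le-\tau(V^\circ\Gamma)$. ∎

### C. Upper Bound

Let $\rho$ minimize $\Phi$, and write $v=v(\rho)$, $\gamma=\gamma(\rho)$. By (3) and (7), $W=(\gamma+B)^{-1}-v$ satisfies $\hat W=0$. For $t\in[0,1]$ put $V_t=v+tW$. Then $V_t\ge c$ for some $c>0$. Fix $h_0>0$ and define
$$\bar{\mathcal I}(R)=\frac1{h_0}\int_0^{h_0}\mathcal I(R+h)\,dh,\qquad f(t)=\sup_{R\ge0}\big[\bar{\mathcal I}(R)-\tau(RV_t)\big].$$

By (5), the objective at $R\wedge u$ is nonincreasing for $u\ge1/c$. By weak compactness, the supremum is therefore attained at some $R_t\le1/c$. The function $f$ is convex and Lipschitz, with $f'(t)=-\tau(R_tW)$ almost everywhere.

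The gradient of $\bar{\mathcal I}$ at $R_t$ is the average $\bar V$ of $V(R_t+h)$. By Proposition 1, this is a mixture of resolvents $(\Gamma_h+R_t)^{-1}$ whose $\Gamma_h$ are local and totally ordered. Optimality of $R_t$ gives (10) with $V=V_t$. Since $V_t^\circ=tW$, Lemmas 3 and 4 give
$$\frac d{dt}\big[f(t)+\tau(\log V_t)\big]=\tau\big(W(V_t^{-1}-R_t)\big)\le0 .$$

The scalar $v$ is a supergradient of $\mathcal I$ at the scalar $\rho$, so $f(0)\le C(\rho)-\rho v+h_0v$. Also $\tau(BV_1)=1-\gamma v=\rho v$. Therefore
$$\mathcal I(B)\le f(1)+\rho v\le f(0)+\log v+\tau(\log(\gamma+B))+\rho v\le\Phi(\rho)+h_0v.$$
Letting $h_0\to0$ gives $\mathcal I(B)\le\min\Phi$.

### D. Lower Bound

*1) The comparison functional.* Fix $\kappa>1$ and $b\ge1+\max\{\|B\|,\kappa/((\kappa-1)\varepsilon)\}$. Let $\varrho$ be the inverse of $\gamma$ on $[\gamma(0),\gamma(b)]$, extended by the constants $0$ and $b$. Put
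$$\nu(t)=\frac1{t+\varrho(t)},\qquad\psi(t)=C(\varrho(t))+\log\nu(t),$$
so that $\psi'=-\nu$. For $0\le R\le b$, define
$$K(R)=\inf_\Gamma\Psi(\Gamma,R),\qquad\Psi(\Gamma,R)=\tau\big(\log(\Gamma+R)+\psi(\Gamma)\big),$$
where $\Gamma$ ranges over the positive invertible elements of $\mathcal L$.

The gradient of $\Psi$ in $\Gamma$ is the local part of $(\Gamma+R)^{-1}-\nu(\Gamma)$. Hence $\Psi(\Gamma\vee t,R)$ is nonincreasing for $t\le\gamma(0)$, and $\Psi(\Gamma\wedge t,R)$ is nondecreasing for $t\ge\gamma(b)$. We may thus restrict to $\gamma(0)\le\Gamma\le\gamma(b)$.

The Golden–Thompson inequality and (7) give
$$\tau(e^{-t(\Gamma+B)})\le\tau(e^{-t\Gamma}e^{-tB})=\textstyle\int\tau(e^{-t(\Gamma+\lambda)})\,\mu(d\lambda).$$
Using $\log u=\int_0^\infty(e^{-t}-e^{-tu})\,dt/t$, we obtain
$$K(B)\ge\min_{\gamma(0)\le u\le\gamma(b)}\Big[\int\log(u+\lambda)\,\mu(d\lambda)+\psi(u)\Big]\ge\min\Phi.$$
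It remains to prove that
$$F(R):=\kappa\,\mathcal I(R/\kappa)-K(R)\ge0\qquad(0\le R\le b), \tag{11}$$
since the theorem then follows by letting $\kappa\downarrow1$.

For local $R$, the choice $\Gamma=\gamma(R)$ gives $K(R)\le\tau(C(R))$. Then (8) and the concavity of $C$ give $F(R)\ge0$. As $F$ is Lipschitz, it suffices to find near-minimizers of $F$ that are nearly local.

*2) Near-minimizers.* For $t\ge b-1$ we have $(\varepsilon^{-1}+t/\kappa)^{-1}\ge1/t$. By (5), $F(R\wedge t)$ is nondecreasing there. So for each $\eta>0$ we can choose $R\le b-1$ with $F(R)\le\inf F+\eta$. Put $V=V(R/\kappa)$.

For $\Gamma_a$ in the restricted range, let $e_a=\Psi(\Gamma_a,R)-K(R)\ge0$. Compare $F$ at $R$ and at $R+\sqrt\eta(R'-R)$. The supergradient inequality and a second-order expansion of the logarithm give
$$\inf_a\big[e_a+\sqrt\eta\,\tau\big((V_a-V)(R'-R)\big)\big]\le O(\eta),\qquad0\le R'\le b,$$
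uniformly in $R'$. By the minimax theorem on this weakly compact interval, a single finite mixture of the $\Gamma_a$ satisfies the bound for all $R'$. Thus $\mathbb Ee_a=O(\eta)$, and (10) holds up to $O(\sqrt\eta)$.

The gradient $\hat V_a-\nu(\Gamma_a)$ is uniformly continuous in $\Gamma_a$, and $K$ is an unconstrained infimum. Hence $\mathbb Ee_a\to0$ implies $\mathbb E\|\hat V_a-\nu(\Gamma_a)\|_\tau\to0$. By (9) and the computation in case 2 of Lemma 3, $\mathbb Eq\ge-o(1)$. Lemma 4 then gives
$$\tau\big(V^\circ(V^{-1}-R)\big)\le o(1).$$
On the other hand, $V^{-1}-R/\kappa$ is local. So the left side equals
$$(1-\kappa)\,\tau(V^\circ V^{-1})=(\kappa-1)\,\tau(V^\circ\hat V^{-1}V^\circ V^{-1})\ge(\kappa-1)\|V\|^{-2}\|V^\circ\|_\tau^2 .$$
Hence $\|V^\circ\|_\tau\to0$ as $\eta\to0$. By (5), $R^\circ=\kappa(V^{-1})^\circ$ also tends to zero. This proves (11). ∎

## Appendix D: Proof of Proposition 1

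### A. Perturbed Systems

In this appendix, $B$ is any bounded sequence that is bounded below by a positive constant. Fix $p_0\in(0,1)$. For $p\in(p_0,1)$, *system $p$* is defined as follows.

It has IID *sites* $\omega_j$. With probability $1-p$, a site is inactive and $\omega_j=\emptyset$. Otherwise $\omega_j=(\vartheta_j,\zeta_j,s_j,\ell_j)$, with $\vartheta_j$ a uniform angle and $\zeta_j\sim\mathcal N(0,p-p_0)$. Put
$$x_j=1_{\omega_j\ne\emptyset}\,e^{i\vartheta_j}s_j+g_j,\qquad y=x+n,\qquad g\sim\mathcal{CN}(0,p\varepsilon I),\quad n\sim\mathcal{CN}(0,pB^{-1}).$$
The observation $O_p$ consists of $y$ and the *tags* $o_j$. An inactive site has tag $\emptyset$. An active site has tag $(\theta_j,\ell_j)$, where $\theta_j=\vartheta_j+\zeta_j$ modulo $2\pi$. Let $V_p$ be the error covariance of $x$, and put $\Gamma_p=V_p^{-1}-B/p$.

For $p'>p$, system $p'$ is obtained from system $p$ and an independent *simulator*. The simulator supplies Gaussian increments for $g$, $n$ and $\zeta$. For each site it also supplies a coin of success probability $(p'-p)/(1-p)$ and a fresh active value of system $p'$. That value is installed if the site is inactive and the coin succeeds.

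Both $O_{p'}$ and the change in $x$ are functions of $O_p$ and the simulator. Hence the error $r_p=u^{\rm H}(x-\mathbb E[x|O_p])$ satisfies
$$\mathbb E|r_{p'}-r_p|^2=u^{\rm H}(V_{p'}-V_p)u. \tag{12}$$

**Lemma 5 (Delocalized Directions).** Let $u$ be a bounded sequence of vectors and $M(p)=\lim u^{\rm H}V_pu$. Suppose that $M$ is right-continuous at $p$ and that
$$\liminf_{\delta\downarrow0}\frac{M(p)-M(p-\delta)}\delta<\infty.$$
If $\|V_pu\|_\infty\to0$, then $\|\Gamma_pV_pu\|_\infty\to0$.

*Proof of Proposition 1.* The function $\lim\tau(V_p)$ is monotone. Choose $p$ at which it is differentiable. Let $w_j$ be the columns of a bounded representative of $\Gamma_p^\circ$, and put $u_j=V_p^{-1}w_j$. The average over $j$ of $|u_j^{\rm H}(V_{p'}-V_p)u_j|$ is $O(|\tau(V_{p'}-V_p)|)$.

Equip the index sequences $j$ with the Loeb limit of the uniform measure [30]. By Fatou's lemma and (6), Lemma 5 applies to $u_j$ for almost every $j$. Thus $(\Gamma_pw_j)_j\to0$ for almost every $j$. Averaging gives $\|\Gamma_p^\circ\|_\tau^2=\tau(\Gamma_p\Gamma_p^\circ)=0$, so $\Gamma_p$ is local.

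Now fix $R\ge0$, and let $V^h\in\mathcal M$ be the unperturbed error covariance at $R+h$. It decreases in $h$. Let $h>0$ be a continuity point of $\tau(V^h)$. The covariance at $R+h+\Delta$ lies between those at $R+h\pm\|\Delta\|$, so
$$\mathcal I(R+h+\Delta)=\mathcal I(R+h)+\tau(V^h\Delta)+o(\|\Delta\|). \tag{13}$$

Apply the preceding argument with $B=R+h$, and let $p_0\to1$. Given the tags, the perturbed input is within $o(\sqrt N)$ of the unperturbed one in average Wasserstein distance. So its information converges to $\mathcal I$ uniformly on bounded sets, and $V_p$ is a supergradient of $\mathcal I$ at $R+h$ up to an error $o(1)$ on such sets. Taking $\Delta$ to be a small multiple of $\operatorname{sign}(V^h-V_p)$ in (13) shows that $\|V_p-V^h\|_\tau\to0$. The inverses are uniformly bounded, so $(V^h)^{-1}-R$ is local.

Define $V(R)=\lim_{h\downarrow0}V^h$. The stated properties follow from this monotone limit and (13). ∎

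### B. Gaussian Coordinates

We identify sequences of random variables with their limits on the Loeb ultraproduct of the probability spaces [30]. Under bounded higher moments, expectations and conditional expectations commute with this limit. An index $k$ now means a sequence $k_N$.

Consider any system of $N$ IID sites and an independent Gaussian vector. A *form of degree $d$* is an $L^2$-bounded sequence of linear combinations of products
$$(\text{centered functions of }a\text{ distinct sites})\times(\text{Hermite polynomial of degree }d-a\text{ in the Gaussian vector}).$$
The site functions come from a fixed finite-dimensional space. They are trigonometric polynomials in the angles, polynomials in the Gaussian site variables, and arbitrary in the discrete variables. By hypercontractivity, forms have bounded moments of all orders.

The coefficients of a form make up a symmetric $d$-tensor. For $d\ge2$, call the form *regular* if every nontrivial flattening of this tensor has operator norm tending to zero. For $d=1$, call it regular if the largest contribution of a single site tends to zero. Let $\mathcal P$ be the span of the limits of regular forms.

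**Lemma 6 (Decomposition; cf. [22], [23]).**

1. The family $\mathcal P$ is jointly Gaussian and independent of the sites $\omega_k$.
2. The closed span of all limits of forms is the $L^2$ space generated by $\mathcal P$ and the sites.
3. Suppose that a subsystem is obtained by applying a fixed map to each site and a linear map to the Gaussian vector, as in the couplings used here. Conditional expectation onto it preserves regular forms. On a function of $G\subset\mathcal P$ and the sites, it acts by integrating out the Gaussian family $G-\mathbb E[G|\text{subsystem}]$ and the discarded site variables.

*Proof.* 1) In a regular form, the largest influence of a site tends to zero. Thus finitely many sites can be deleted at no cost. By the invariance principle [24], replacing all site functions by Gaussians with the same covariance does not change the limit law. Every nontrivial self-contraction of the tensor is bounded by a flattening norm times the tensor norm, so it tends to zero. Gaussian chaoses with vanishing self-contractions have jointly Gaussian limits [25].

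2) We induct on $d$. A form of degree one that is orthogonal in the limit to all single-site functions is regular. For $d\ge2$, consider products of two forms whose positive degrees sum to $d$. Such a product differs from its degree-$d$ part by forms of lower degree. By induction, that part is measurable with respect to $\mathcal P$ and the sites. A form orthogonal in the limit to all these parts has a tensor $T$ with $\langle T,T_1\otimes T_2\rangle\to0$ for all bounded $T_1,T_2$. It is therefore regular. Orthogonal decomposition gives one inclusion. The other holds because products of forms are sums of forms, and polynomials are dense.

3) Conditional expectation acts on each tensor factor separately. It therefore preserves forms and regularity, and by part 2 it preserves the generated $L^2$ spaces. The difference $G-\mathbb E[G|\text{subsystem}]$ is orthogonal to the regular forms of the subsystem. By part 1, it is independent of them and of the sites. ∎

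### C. Proof of Lemma 5

Write $r=r_p=X-m$, where $X=-u^{\rm H}n$ and $m=\mathbb E[X|O_p]$. Call a limit variable *observable* if it is measurable with respect to limits of functions of $O_p$. The error $r$ is orthogonal to every square-integrable observable variable.

We have $\mathbb E[rx^{\rm H}]=-\mathbb E[rn^{\rm H}]=u^{\rm H}V_p$. Gaussian integration by parts in $n$ gives $\mathbb E\,\partial_ym=u^{\rm H}V_pB/p$. Integration by parts in $g$ then gives $\mathbb E[rg^{\rm H}]=p\varepsilon\,u^{\rm H}V_p\Gamma_p$. So we are given that $\mathbb E[r\bar x_k]=0$ for every index $k$, and we must prove that $\mathbb E[r\bar g_{k_0}]=0$ for an arbitrary index $k_0$.

The *rotation* by $\alpha$ adds $\alpha$ to every $\vartheta_j$ and multiplies $g$ and $n$ by $e^{i\alpha}$. It preserves the law of the system, and it multiplies $m$ and $r$ by $e^{i\alpha}$.

*Step 1: Smooth approximants.* Take $p<p_1<p_2$. Let $\chi_0$ be a radial truncation of the variable $m$ of system $p_2$, and put
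$$\chi=\mathbb E[\chi_0|O_{p_1}],\qquad\phi=\mathbb E[\chi|O_p].$$
By (12) and right-continuity, a sequence of such $\phi$ converges to $m$ in $L^2$. Rotation multiplies each $\phi$ by $e^{i\alpha}$.

As a function of $(\theta,y)$, $\phi$ is a Gaussian convolution of a bounded function. Its gradient and Hessian are therefore bounded in Euclidean and Frobenius norm, uniformly in $N$. Let $\mathsf L$ be the sum of the operators $-\partial_{\vartheta_j}^2$ and the Ornstein–Uhlenbeck number operators of $\zeta,g,n$. The chain rule and Bochner's identity give
$$\|\mathsf L\phi\|_{L^2}=O(1). \tag{14}$$

Next let $\operatorname{Var}_j$ denote variance over $\omega_j$, and let $\sigma_j$ be the simulator's variables at site $j$. With probability $p_1-p$, site $j$ is inactive and its coin succeeds. Bound $\operatorname{Var}_j\phi$ by the mean squared change in $\phi$ when the site is switched from inactive to active. Jensen's inequality and then Bessel's inequality give
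$$(p_1-p)\sum_j\mathbb E\operatorname{Var}_j\phi\le\sum_j\mathbb E\big|\mathbb E[\chi|O_p,\sigma_j]-\phi\big|^2\le\mathbb E|\chi|^2. \tag{15}$$

By (14) and (15), truncating the spectrum of $\mathsf L$ and the number of sites in each Hoeffding term approximates $\phi$ by sums of forms. The same holds for $\chi$ in system $p_1$.

*Step 2: Coordinates.* By Lemma 6, each approximant is a function
$$\phi=F(G,\omega_S),$$
where $S\ni k_0$ is a countable set of indices and $G=(G_l)\subset\mathcal P$ is a countable family of independent real standard Gaussians. We use the same $S$ and $G$ for all approximants, and hence for $m$. We include the normalized real and imaginary parts of $g_k$, $k\in S$, among the $G_l$. We also arrange that their complex span contains $X$, the $n_k$ for $k\in S$, and the conditional expectations of the Gaussian coordinates of each $\chi$.

Rotation and $e^{-t\mathsf L}$ commute and act on tensor factors separately. So each regular form is a finite sum of regular joint eigenvectors. We can therefore group $G$ into blocks of one or two coordinates, each having an $\mathsf L$-eigenvalue $w$ and rotating at an integer speed of modulus at most $w$. Let $\Omega$ be the resulting block-diagonal skew-symmetric generator of rotation.

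For $k\in S$, attach $\omega_k$ to the block of $g_k$, and call this a *site block*. The other blocks are *ordinary*. All blocks are independent. Put $Z=x_k/\sqrt{p\varepsilon}$ on the site block $k$, viewed as two real coordinates, and $Z=G$ on ordinary blocks.

The other coordinates depend negligibly on $(\omega_k,g_k)$. Hence $F$ depends on site block $k$ only through its tag and its $Z$-coordinates, and it is Lipschitz in $\theta_k$. We regard $F$ as a function of $Z$ and the tags. Its gradient $\nabla F$ in $Z$ equals its gradient in $G$.

Apply part 3 of Lemma 6 to two copies of the system coupled by $e^{-t\mathsf L}$. It shows that, in these coordinates, $\mathsf L$ is the sum of the site operators and the block number operators weighted by $w$. The bound $\|(1-e^{-t\mathsf L})\phi\|_{L^2}=O(t)$ passes to the limit, so $\mathsf LF\in L^2$.

Let $\mathsf R_d$ generate the rotation of the first $d$ blocks. On the Hermite–Fourier basis, $|\mathsf R_d|\le\mathsf L$. Hence $\mathbb E\|\Omega\nabla F\|^2\le\|\mathsf LF\|_{L^2}^2<\infty$, and dominated convergence gives the Euler identity
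$$\mathsf R_dF=\sum_{\text{first }d\text{ blocks}}\big(\Omega Z\cdot\nabla F+\partial_\theta F\big)\longrightarrow iF\quad\text{in }L^2. \tag{16}$$
Here the dot product is bilinear, and $\partial_\theta$ occurs only for active site blocks.

*Step 3: Translates are observable.* Let $h$ be a finitely supported real sequence and $H=\sum h_lG_l$. We first find a sum $H'$ of regular forms of the simulator such that
$$\mathbb E[H'\mid\text{system }p_1]=\mathbb E[H\mid\text{system }p_1]. \tag{17}$$

It suffices to do this linearly on each tensor factor. For Gaussian factors, rescale the increment. For a site factor whose conditional expectation is $f$, use $f(\emptyset)+1_{\rm success}f'(\text{fresh value})$, where $f'$ solves
$$\pi f'+(1-\pi)\Pr(\text{success})\,\mathbb Ef'=f-f(\emptyset),\qquad\pi=\frac{p_1-p}{p_1}.$$
This equation has a unique solution, which proves (17).

The variable $\mathbb E[\chi\,e^{H'-\mathbb EH'^2/2}\mid\text{system }p]$ is observable, because $\chi$ is a function of $O_p$ and the simulator. We compute it by Lemma 6. If $G^+$ is a Gaussian coordinate of $\chi$, the exponential tilt shifts $G^+-\mathbb E[G^+|\text{system }p]$ by $\mathbb E[G^+H']$, which equals $\mathbb E[G^+H]$ by (17). Replacing $G$ by $G+h$ shifts $\mathbb E[G^+|\text{system }p]$ by the same amount. Thus the variable equals $F(G+h,\omega_S)$.

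We may also replace finitely many tags. The law of $(o_k,x_k)$ is equivalent to the product of its marginals, with a density that does not depend on $N$. So replacing $o_k$ by an independent copy, with $y$ fixed, commutes with the limit. For almost every value of that copy, the result is observable. By continuity in $\theta_k$, it is observable for every value.

Let $T$ denote any map that, on finitely many initial blocks, adds a fixed vector $h$ to $Z$ and replaces the tags by fixed values $\tilde o$. We have shown that $F\circ T$ is observable.

Let $\mathcal F$ be generated by all these variables and the tags in $S$. Then $\mathbb E[r|\mathcal F]=0$, and $\mathcal F$ is invariant under finitely supported translations of $G$. By difference quotients, $(\nabla F)\circ T$ and $(\partial_{\theta_k}F)\circ T$ are $\mathcal F$-measurable.

*Step 4: A covariance bound.* Put $c=\mathbb E[\bar rZ\mid\mathcal F]$. We claim that $\mathbb E\|c\|^2<\infty$.

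Conditioning on system $p-\delta$ multiplies the variance of a Gaussian linear functional by $1-\delta/p$. For a centered site function, it removes at least a fraction $\delta(1-p)/(1-p+\delta)$ of the variance, as one sees on the event that the site is inactive in system $p-\delta$. So it contracts variances on $\mathcal P$ by a factor at most $1-\beta\delta$, for some $\beta>0$ and all small $\delta$.

Let $r^{(d)}$ be the part of $r$ of Hermite degree $d$ in $G$. Part 3 of Lemma 6 and (12) give
$$\sum_d\big(1-(1-\beta\delta)^d\big)\|r^{(d)}\|^2\le\big\|r-\mathbb E[r|\text{system }p-\delta]\big\|^2\le M(p)-M(p-\delta).$$
Dividing by $\delta$ and using Fatou's lemma, we get $\mathbb E\|\nabla r\|^2=\sum_dd\|r^{(d)}\|^2<\infty$.

For bounded $\mathcal F$-measurable $f$, we have $\mathbb E[\bar r\,f(G+h,\omega_S)]=0$. Changing variables and differentiating at $h=0$ gives $\mathbb E[\bar rG|\mathcal F]=\mathbb E[\nabla\bar r|\mathcal F]$. This proves the claim on ordinary blocks.

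On site blocks, $x_k+n_k$ is observable, so $x_k$ may be replaced by $-n_k$ in the definition of $c$. The sequence $(n_k)_{k\in S}$ is the image of $G$ under a matrix bounded on $\ell^2$, since $B^{-1}$ is bounded. The claim follows.

*Step 5: Orthogonality.* Fix $h$, and draw $\tilde o$ independently from the law of the tags. Then $T$ changes the law of the tags and $Z$ by a density having all moments. So (16), composed with $T$, converges in $L^{3/2}$.

Multiply it by $\bar r$, which has all moments, and condition on $\mathcal F$ and $\tilde o$. The terms $iF\circ T$, $(\partial_\theta F)\circ T$ and $\Omega h\cdot(\nabla F)\circ T$ contribute zero. Since $\Omega$ is skew-symmetric, what remains is
$$c\cdot(\Omega\nabla F)\circ T=0\quad\text{almost surely}. \tag{18}$$
The series converges by Steps 2 and 4.

By Fubini's theorem, almost surely (18) holds for almost all $(h,\tilde o)$ at once. We may therefore average the first $d$ blocks in the argument of $\nabla F$ over their own law, keeping $c$ fixed:
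$$c\cdot\mathbb E[\Omega\nabla F\mid\text{blocks after the }d\text{th}]=0.$$
As $d\to\infty$, reverse martingale convergence and the zero–one law give $c\cdot\Omega\,\mathbb E\nabla F=0$.

Now $\mathbb E\nabla F=\mathbb E[G\phi]$, and rotation invariance gives $\Omega\,\mathbb E[G\phi]=-i\,\mathbb E[G\phi]$. Taking expectations, we obtain
$$\sum_l\mathbb E[\bar rZ_l]\,\mathbb E[G_l\phi]=0. \tag{19}$$

*Step 6: Conclusion.* The site blocks contribute nothing to (19). Indeed, $\mathbb E[\bar rx_k]=0$ by hypothesis, and $\mathbb E[\bar r\bar x_k]=0$ by rotation invariance.

Let $P$ be the orthogonal projection onto the closed complex linear span of the ordinary coordinates. Then (19) says that $\mathbb E[\bar r\,P\phi]=0$. Letting $\phi\to m$ gives $\mathbb E[\bar r\,Pm]=0$. Since $PX=X$,
$$\mathbb E|r|^2=\mathbb E[\bar rX]=\mathbb E[\bar r\,P(X-m)]=\mathbb E|Pr|^2 .$$
Thus $r=Pr$, which is orthogonal to $g_{k_0}$. ∎

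## Appendix E: Proof of Theorem 4

We may take $y=B_D^{1/2}s+n$ with standard noise.

*1) Uniqueness.* Let $i(t)$ be the limit in Theorem 3 for the matrix $tB$. It is concave, hence differentiable outside a countable set. At a point of differentiability, every minimizer $\rho$ satisfies $i'(t)=\int\lambda\,(\gamma(\rho)+t\lambda)^{-1}\mu(d\lambda)$. This determines $\rho$, because $\gamma$ is strictly increasing. Conversely, by Danskin's theorem, a unique minimizer at $t=1$ makes $i$ differentiable there.

*2) Vanishing side information.* Let $k$ map the constellation into $(0,1)$. Given $s$, draw independent bits $K_j$ with $\Pr(K_j=1|s)=k(s_j)$. Let $\ell_j$ reveal $K_j$ with probability $\delta$ and be an erasure otherwise. Write $\ell_{-j}$ for the labels other than $\ell_j$.

We claim that if $\delta=\delta_N\to0$, the posteriors of $s_j$ given $y$ and given $(y,\ell_{-j})$ differ by $o(1)$ in probability.

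The labels change the normalized information by $O(\delta)$. With or without them, it is concave in $t$, and its derivative at $t=1$ is the normalized MMSE of $n$. Both derivatives therefore tend to $i'(1)$, so
$$\mathbb E\big\|\mathbb E[n|y,\ell]-\mathbb E[n|y]\big\|^2=o(N). \tag{20}$$

Split $y$ into its part $y_\perp$ orthogonal to the $j$th column of $B_D^{1/2}$ and its normalized coordinate $s_j+\xi_j+n_j'$ along that column. Here $\xi_j$ is the interference, and $n_j'\sim\mathcal{CN}(0,1/B_{jj})$ is independent of $(s,\ell,y_\perp)$. Since $B_{jj}\to\mu_1>0$ in probability, $\xi_j$ is tight.

Let $\nu$ and $\nu'$ be the conditional laws of $\xi_j$ given $y_\perp$ and given $(y_\perp,\ell_{-j})$. Let $p$ and $p'$ be the densities of their convolutions with the law of $s_j+n_j'$. Tweedie's formula, (20) and Jensen's inequality give
$$\int|\nabla\log p'-\nabla\log p|^2\,p'\longrightarrow0\quad\text{in probability}.$$

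The pair of random measures $(\nu,\nu')$ is tight. Weak convergence of these measures implies pointwise convergence of the positive densities and their gradients. By Fatou's lemma, every subsequential limit has $p=p'$. The characteristic function of $s_j$ is analytic, so it is nonzero on a dense set. Hence $\nu=\nu'$ in the limit. The posterior of $s_j$ is a continuous function of the interference law, $B_{jj}$ and the observed coordinate. This proves the claim.

*3) Identification of the posterior.* Let $f_N(\delta)=N^{-1}I(s;\ell\mid y)$. Then
$$f_N'(\delta)=\frac1N\sum_jI(s_j;K_j\mid y,\ell_{-j}).$$
By part 2, $f_N'(\delta_N)-f_N'(0)\to0$ whenever $\delta_N\to0$. The chain rule and the labelled form of Theorem 3 give
$$f_N(\delta)\to f(\delta)=\delta I(s;K)+\min\Phi_\delta-\min\Phi_0,$$
where $\Phi_\delta$ is the potential with labels. Hence $f_N'(0)\to f'(0)$.

At a fixed point, the integral in (2) has zero derivative in $v$. With $Y=\sqrt{\rho^*}s+z$, Danskin's theorem therefore gives
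$$f'(0)=I(s;K)+I(s;Y|K)-I(s;Y)=I(s;K\mid Y).$$

Let $\pi_j$ be the posterior of $s_j$ given $y$, let $\pi$ be that of $s$ given $Y$, and let $h_2$ be the binary entropy. We have proved that
$$\mathbb E\,h_2(k\cdot\pi_j)\to\mathbb E\,h_2(k\cdot\pi)\quad\text{for every }k.$$
No derivative of $h_2$ vanishes at $1/3$. Expanding around $k\equiv1/3$ shows that every limit law of $\pi_j$ has the same moments as $\pi$. These laws are supported on a simplex, so they coincide.

The MMSE and the MAP BER are expectations of bounded functions of the posterior that are continuous almost everywhere under the law of $\pi$. They therefore converge to their scalar values. ∎

## References

[1] L. Liu, Y. Chi, S. Huang, and Z. Zhang, "Random multiplexing," *IEEE Trans. Inf. Theory*, vol. 72, no. 4, 2026; arXiv:2512.24087.

[2] J. Ma and L. Ping, "Orthogonal AMP," *IEEE Access*, 2017.

[3] S. Rangan, P. Schniter, and A. K. Fletcher, "Vector approximate message passing," *IEEE Trans. Inf. Theory*, 2019.

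[4] L. Liu, S. Huang, and B. M. Kurkoski, "Memory AMP," *IEEE Trans. Inf. Theory*, 2022.

[5] K. Takeuchi, "Rigorous dynamics of expectation-propagation-based signal recovery from unitarily invariant measurements," *IEEE Trans. Inf. Theory*, 2020.

[6] R. Dudeja, S. Sen, and Y. M. Lu, "Spectral universality in regularized linear regression with nearly deterministic sensing matrices," *IEEE Trans. Inf. Theory*, 2024.

[7] T. Wang, X. Zhong, and Z. Fan, "Universality of approximate message passing algorithms and tensor networks," *Ann. Appl. Probab.*, 2024.

[8] N. Gorini, C. Jones, D. Kunisky, and L. Pesenti, "Universality of first-order methods on random and deterministic matrices," arXiv:2604.11729.

[9] J. Dong, L. Liu, X. Yuan, and B. Bai, "A universal random precoding framework for MIMO systems," arXiv:2608.11828.

[10] K. Takeda, S. Uda, and Y. Kabashima, "Analysis of CDMA systems that are characterized by eigenvalue spectrum," *Europhys. Lett.*, 2006.

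[11] A. M. Tulino, G. Caire, S. Verdú, and S. Shamai, "Support recovery with sparsely sampled free random matrices," *IEEE Trans. Inf. Theory*, 2013.

[12] G. Reeves and H. D. Pfister, "The replica-symmetric prediction for random linear estimation with Gaussian matrices is exact," *IEEE Trans. Inf. Theory*, 2019.

[13] J. Barbier, N. Macris, M. Dia, and F. Krzakala, "Mutual information and optimality of approximate message-passing in random linear estimation," *IEEE Trans. Inf. Theory*, 2020.

[14] J. Barbier, N. Macris, A. Maillard, and F. Krzakala, "The mutual information in random linear estimation beyond i.i.d. matrices," *Proc. ISIT*, 2018.

[15] Y. Li, Z. Fan, S. Sen, and Y. Wu, "Random linear estimation with rotationally-invariant designs: Asymptotics at high temperature," *IEEE Trans. Inf. Theory*, 2024; arXiv:2212.10624.

[16] A. Maleki et al., "High-dimensional statistics: Reflections on progress and open problems," arXiv:2605.05076.

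[17] B. Çakmak, H. Yan, A. Fengler, G. Caire, and L. Liu, "An orthogonal approximate message passing framework for multiuser communications," arXiv:2606.26777.

[18] Z. Fan, T. Misiakiewicz, L. Wang, and G. G. Wen, "Dynamical mean-field limit and replica-symmetric free energy for the orthogonally-invariant SK model," arXiv:2607.10102.

[19] OpenAI, "All-temperature pressure for orthogonally invariant Ising spin glasses," preprint, github.com/openai/math, 2026.

[20] M. Opper and O. Winther, "Expectation consistent approximate inference," *J. Mach. Learn. Res.*, 2005.

[21] H.-B. Chen, J.-C. Mourrat, and J. Xia, "Statistical inference of finite-rank tensors," *Ann. H. Lebesgue*, 2022.

[22] A. De and R. Servedio, "Efficient deterministic approximate counting for low-degree polynomial threshold functions," *Proc. STOC*, 2014; arXiv:1311.7178.

[23] R. Herry, D. Malicet, and G. Poly, "Limit distributions for polynomials with independent and identically distributed entries," arXiv:2412.06749.

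[24] E. Mossel, R. O'Donnell, and K. Oleszkiewicz, "Noise stability of functions with low influences: Invariance and optimality," *Ann. Math.*, 2010.

[25] G. Peccati and C. A. Tudor, "Gaussian limits for vector-valued multiple stochastic integrals," *Séminaire de Probabilités XXXVIII*, 2005.

[26] G. Reeves, H. D. Pfister, and A. Dytso, "Mutual information as a function of matrix SNR for linear Gaussian channels," *Proc. ISIT*, 2018.

[27] Y. Polyanskiy and Y. Wu, "Wasserstein continuity of entropy and outer bounds for interference channels," *IEEE Trans. Inf. Theory*, 2016.

[28] C. St. J. A. Nash-Williams, "Edge-disjoint spanning trees of finite graphs," *J. London Math. Soc.*, 1961.

[29] A. M. Sinclair and R. R. Smith, *Finite von Neumann Algebras and Masas*. Cambridge Univ. Press, 2008.

[30] P. A. Loeb, "Conversion from nonstandard to standard measure spaces and applications in probability theory," *Trans. Amer. Math. Soc.*, 1975.

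[31] A. Montanari, "Estimating random variables from random sparse observations," *Eur. Trans. Telecommun.*, 2008.
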